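\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Largest gaps in the spectrum of generic surfaces of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest gap between the Laplace eigenvalues below $T$ of
a surface with integrable geodesic flow. The Poisson model of Berry
and Tabor predicts that this gap is generically asymptotic to $\log T$
mean spacings. For almost every flat torus, the best known lower bound
is $2.006$ mean spacings. We prove the prediction for almost every
smooth sphere of revolution with a single nondegenerate equator. We
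also determine the almost sure second order behaviour, and show that
the fluctuations obey the Gumbel law.

A gap of this size is an event of probability about $1/T$, which
correlations of bounded order cannot detect. To reach it we split off
from the random metric many independent perturbations, each of which
moves only the eigenvalues attached to one thin family of invariant
tori. The problem then reduces to a bound for pairs of lattice points.
\end{abstract}

\section{Introduction}

Consider the Laplacian on a closed surface, and let $\Delta(T)$ be the
length of the longest open subinterval of $[0,T]$ which contains no
eigenvalue.

Berry and Tabor~\cite{BT} conjectured that the spectrum of a generic
integrable system, with its systematic multiplicities removed, behaves
like a Poisson process. For a Poisson process of intensity $\rho$ one
has almost surely
\begin{equation}\label{eq:cramer}
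\Delta(T)\sim\frac{\log T}{\rho},
\end{equation}
and $\rho\Delta(T)-\log(\rho T)$ converges in distribution to the
Gumbel law. Thus \eqref{eq:cramer} is the spectral counterpart of
Cram\'er's conjecture on the gaps between primes.

Most of the rigorous work concerns flat tori. The pair correlation is
Poissonian for almost every torus, by Sarnak~\cite{S}, and for every
Diophantine torus, by Eskin, Margulis and Mozes~\cite{EMM}. The
smallest gaps of rectangles were studied by Blomer, Bourgain,
Radziwi{\l}{\l} and Rudnick~\cite{BBRR}. Much less is known about the
large gaps. Aistleitner, Blomer and Radziwi{\l}{\l}~\cite{ABR} used
the triple correlation to show that almost every flat torus has
infinitely many gaps of at least $2.006$ mean spacings. For the square
torus one knows $\log T\ll\Delta(T)\ll T^{1/4}$, see~\cite{R,BC}. For
generic surfaces of revolution, the remainder estimate of Colin de
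Verdi\`ere~\cite{CdV} gives $\Delta(T)\ll T^{1/3}$.

Sinai~\cite{Si} and Major~\cite{Ma} proved a Poisson law for the
number of lattice points in a strip of fixed area along a random
curve. Their curves are not twice differentiable, and so do not come
from a smooth metric. The size of the largest gap is known for random
matrices~\cite{BB,FW} and, by recent work of Peres and Yang~\cite{PY},
for dilated lacunary sequences. To our knowledge, \eqref{eq:cramer}
has not been established for any Laplacian.

We work with spheres of revolution. For $q\in C^\infty[-1,1]$ put
$h(z)=1+(1-z^2)q(z)$. If $h>0$, then
\begin{equation}\label{eq:metric}
g_q=h(\cos\theta)^2\,d\theta^2+\sin^2\theta\,d\varphi^2
\end{equation}
is a smooth metric on $S^2$. Up to scaling, these are all the smooth
metrics of revolution for which the radius of the parallels has a
single critical point, and this point is nondegenerate
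(cf.~\cite[chapter 4]{Be}). The angular momenta $m$ and $-m$ give the
same eigenvalues, so the relevant density is half of the one in Weyl's
law:
\begin{equation*}
\rho=\rho(q):=\frac{\operatorname{area}(S^2,g_q)}{8\pi}
=\frac14\int_{-1}^1h(z)\,dz.
\end{equation*}

Fix any $q_*\in C^\infty[-1,1]$, and any numbers $\sigma_n>0$ with
\begin{equation}\label{eq:sigma}
\exp(-n^{1/50})\ll\sigma_n\ll_A(1+n)^{-A}\qquad\text{for every }A>0.
\end{equation}
Let $\xi_n$ be independent standard Gaussians, and define $q$ by
\begin{equation}\label{eq:random}
q(\cos\theta)=q_*(\cos\theta)+\sum_{n\ge0}\sigma_n\xi_n\cos n\theta.
\end{equation}
Then $q$ is almost surely smooth, and $h>0$ with positive probability.

\begin{theorem}\label{thm:as}
For almost every $q$ with $h>0$, the metric $g_q$ satisfies
\begin{equation*}
\Delta(T)\sim\frac{8\pi}{\operatorname{area}(S^2,g_q)}\,\log T.
\end{equation*}
More precisely,
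\begin{equation*}
\liminf_{T\to\infty}\frac{\rho\Delta(T)-\log T}{\log\log T}=0,\qquad
\limsup_{T\to\infty}\frac{\rho\Delta(T)-\log T}{\log\log T}=1.
\end{equation*}
\end{theorem}

\begin{theorem}\label{thm:gumbel}
For every $y\in\R$,
\begin{equation*}
\lim_{T\to\infty}\PP\big(\rho\Delta(T)-\log(\rho T)\le y\ \big|\ h>0\big)
=\exp(-e^{-y}).
\end{equation*}
\end{theorem}

\paragraph{Remark:} All the constants are those of the Poisson
process. Since $q_*$ is arbitrary, the conclusion of theorem
\ref{thm:as} is prevalent, in the sense of~\cite{HSY}, among the
metrics \eqref{eq:metric}. It fails for the round sphere, where
$\Delta(T)\asymp\sqrt T$. We have not optimized the exponent $1/50$.
The proof uses a growing number of parameters, and does not apply to
finite dimensional families such as flat tori.

\medskip

The main difficulty is that we need the probability of an event of
size $1/T$ with a small \emph{relative} error. The eigenvalues are
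indexed by lattice points, which we divide into $(\log T)^6$ thin
sectors. In section \ref{sec:model} we study a model in which the
sectors are independent. The probability that a window is empty is
then a product, and each factor is determined accurately enough by the
mean and by an upper bound for pairs. That bound is proved in section
\ref{sec:pairs}, by averaging over two parameters in the spirit
of~\cite{S}. In section \ref{sec:recouple} we show that the true
spectrum reduces to the model after conditioning on most of the
randomness. Splitting an independent bump off a Gaussian field is a
familiar device, used for example in~\cite{NS}.

\section{The distribution of long gaps in a decoupled model}
\label{sec:model}

For $0\le s\le1$ define
\begin{equation}\label{eq:G}
G(s)=G_q(s):=s+\frac1\pi\int\limits_{z^2\le1-s^2}
h(z)\frac{\sqrt{1-s^2-z^2}}{1-z^2}\,dz=1+(\A q)(1-s^2),
\end{equation}
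where
\begin{equation*}
(\A q)(w):=\frac1\pi\int_{-\sqrt w}^{\sqrt w}q(z)\sqrt{w-z^2}\,dz.
\end{equation*}
The second equality in \eqref{eq:G} holds because $G\equiv1$ when
$h\equiv1$. Differentiating under the integral, we find
\begin{equation}\label{eq:P}
\frac{\partial}{\partial x}\big(xG(m/x)\big)=P(m/x),\qquad
P(s):=\frac1\pi\int_{-1}^1\frac{h(v\sqrt{1-s^2})}{\sqrt{1-v^2}}\,dv,
\end{equation}
and Fubini's theorem gives
\begin{equation}\label{eq:rho}
\frac12\int_0^1P(s)\,ds=\rho.
\end{equation}
Since $P>0$ and $G(1)=1$, for integers $0\le m\le k$ the
Bohr--Sommerfeld equation
\begin{equation}\label{eq:BS}
\sqrt\lambda\,G(m/\sqrt\lambda)=k+\tfrac12
\end{equation}
has a unique solution $\lambda=\lambda_{mk}>m^2$. These numbers differ
from the eigenvalues by $O(1)$, see section \ref{subsec:CdV}.

For $B>1$ let $\Omega_B$ be the set of $q$ with $h\ge1/B$ and
$\|q\|_{C^2}\le B$. On $\Omega_B$ the functions $G$ and $P$ are
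uniformly Lipschitz and lie between two positive constants. (For $P$,
note that the even part of $h$ is a Lipschitz function of $z^2$.) In
this section and the next one we fix a \emph{non-random}
$q\in\Omega_B$ and non-random numbers $V_{mk}$ with $|V_{mk}|\le B$.
The estimates are uniform in these data, and the implied constants may
depend on $B$.

\paragraph{Notation:} For large $T$ put
\begin{equation*}
\ell=\log T,\quad J=\lceil\ell^6\rceil,\quad\delta=\ell^{-9},\quad
K=\lceil\ell^{38}\rceil,\quad\tau=\exp(-\ell^{9/10}).
\end{equation*}
Thus $1/\tau$ exceeds every power of $\ell$, while $1/\tau=T^{o(1)}$.
The \emph{sectors} are the intervals $A_j=[(j-1)/J,\,j/J)$,
$1\le j\le J$. We write $\|\cdot\|$ for the distance to the nearest
integer.

\begin{lemma}\label{lem:bump}
There are polynomials $b_j:[0,1]\to[0,1]$ of degree at most $K$, and
functions $\chi_j:[0,1]\to[0,1]$ with Lipschitz constant $O(K^2)$,
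such that $\chi_j=0$ outside the interior of $A_j$, $\chi_j=1$ at the
points of $A_j$ at distance at least $\delta$ from its ends, and
\begin{equation*}
|\chi_j(s)-b_j(1-s^2)|\le T^{-2}\qquad(0\le s\le1).
\end{equation*}
\end{lemma}

\begin{proof}
Shorten $A_j$ by $\delta/2$ at each end, and take the image of the
resulting interval under $s\mapsto1-s^2$. Let $b_j$ be the $K$-th
Bernstein polynomial of the indicator function of this image. Since
$|s^2-s'^2|\ge|s-s'|^2$, Hoeffding's inequality shows that
$b_j(1-s^2)$ is within $2\exp(-K\delta^4/8)\le T^{-2}$ of $0$,
respectively $1$, on the two sets in the statement. Take
$\chi_j(s)=\psi(b_j(1-s^2))$, where $\psi=0$ on $[0,T^{-2}]$, $\psi=1$
on $[1-T^{-2},1]$, and $\psi$ is linear in between. The Lipschitz
bound follows from Markov's inequality for polynomials.
\end{proof}

Let $t_j,t_j'$ $(1\le j\le J)$ be independent centred Gaussians of
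variance $\tau^2$, each conditioned to lie in
$[-\tau\ell,\tau\ell]$. Their common density $\omega$ has supremum and
total variation $O(1/\tau)$. Define
\begin{equation}\label{eq:Gtilde}
\tilde G(s)=\tilde G_q(s):=G(s)+\sum_{j=1}^J
\big(t_j+t_j'(1-s^2)\big)\chi_j(s).
\end{equation}
The difference $\tilde G-G$ is $O(\tau\ell)$, has Lipschitz constant
$o(1)$, and vanishes at $s=1$. Hence
\begin{equation}\label{eq:monotone}
\frac{\partial}{\partial x}\big(x\tilde G(m/x)\big)\asymp1,
\end{equation}
and \eqref{eq:BS}, with $\tilde G$ in place of $G$, has a unique
solution $\tilde\lambda_{mk}$. We call $\tilde\lambda_{mk}+V_{mk}$ the
\emph{level} of the point $(m,k)$, and
$s_{mk}:=m/\tilde\lambda_{mk}^{1/2}$ its \emph{direction}. An interval
is \emph{empty} if it contains no level.

The set of points with direction in $A_j$, together with their levels,
is determined by the restriction of $\tilde G$ to $A_j$, and so by
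$(t_j,t_j')$. Therefore \emph{different sectors are independent}.

Fix $0<\kappa\le1$, and let $a$ run over
$\kappa\Z\cap[T^{9/10},T]$. For $|y|\le2\log\ell$ define $L(a)$ by one
of the two rules
\begin{equation*}
\text{(A)}\quad\rho L(a)=\log T+y,\qquad\qquad
\text{(B)}\quad\rho L(a)=\log a+y.
\end{equation*}
Let $X_a=1$ if $[a,a+L(a))$ is empty and $[a-\kappa,a)$ is not, and
let $X_a=0$ otherwise. Put
\begin{equation*}
W=\sum_aX_a,\qquad p(a)=e^{-\rho L(a)},\qquad
\mu=(1-e^{-\rho\kappa})\sum_ap(a).
\end{equation*}
Then $\mu\asymp e^{-y}$ in case (A), and $\mu\asymp\ell e^{-y}$ in
case (B).

\begin{theorem}\label{thm:model}
If $\mu$ stays bounded as $T\to\infty$, then
$\PP(W=0)=e^{-\mu}+o(1)$. If $\mu\ge1$, then for every fixed $r$,
\begin{equation*}
\PP(W=0)\ll_{r,\kappa}\mu^{-r}+\ell^{-2}.
\end{equation*}
\end{theorem}

\begin{proof}
By proposition \ref{prop:moments} below, each factorial moment of $W$
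agrees with that of a Poisson variable of mean $\mu$, up to a factor
$1+O(\ell^{-2})$. The first claim follows from the Bonferroni
inequalities. For $\mu\ge1$ the central moment of order $2r$ of the
Poisson variable is $O(\mu^r)$. Hence
$\EE(W-\mu)^{2r}\ll\mu^r+\mu^{2r}\ell^{-2}$, which gives the second
claim.
\end{proof}

\subsection{The mean}

\paragraph{Definition:} A \emph{window} is an interval $I$ together
with a \emph{base point} $E=x^2\in[T^{9/10},T]$ such that
$I\subset[E-5B\ell,E+5B\ell]$. An integer $m$ is \emph{interior} for
this window if $m/x$ lies in some $A_j$, at distance at least
$2\delta$ from its ends. A point $(m,k)$ is a \emph{hit} if $m$ is
interior and its level lies in $I$.

\medskip

A point whose level lies in $I$ has $s_{mk}=m/x+O(\ell/E)$. So the
direction of a hit lies in the sector containing $m/x$. By
\eqref{eq:monotone}, there is at most one hit with a given $m$.

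\begin{lemma}\label{lem:mean}
If $m$ is interior, the probability of a hit with this $m$ is
\begin{equation*}
\frac{|I|\,P(m/x)}{2x}\big(1+O(\tau\ell)\big).
\end{equation*}
Consequently the expected number of hits is $O(\ell/J)$ in each
sector, and $\rho|I|+O(\ell^{-2})$ in total.
\end{lemma}

\begin{proof}
Let $m/x\in A_j$, and condition on $t_j'$. For $\lambda=E+O(\ell)$ we
have $\chi_j(m/\sqrt\lambda)=1$. Thus $\tilde\lambda_{mk}=\lambda$ if
and only if $t_j=f_k(\lambda)$, where
\begin{equation*}
f_k(\lambda)=\frac{k+1/2}{\sqrt\lambda}-G(m/\sqrt\lambda)
-t_j'(1-m^2/\lambda).
\end{equation*}
So $(m,k)$ is a hit exactly when $t_j$ lies in the interval
$Y_k=f_k(I-V_{mk})$. By \eqref{eq:P},
\begin{equation*}
f_k'(\lambda)=-\frac{P(m/\sqrt\lambda)+t_j'(1+m^2/\lambda)
+f_k(\lambda)}{2\lambda}.
\end{equation*}
It follows that every $Y_k$ which meets the support of $\omega$ has
length
\begin{equation*}
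\frac{|I|\,P(m/x)}{2E}\big(1+O(\tau\ell)\big),
\end{equation*}
and lies within $O(\ell/E)$ of $f_k(E)$. The numbers $f_k(E)$ form a
progression of step $1/x$. It extends beyond the support of $\omega$
on both sides, because $G(m/x)-m/x\gg\delta$. Hence the sum over $k$
of the averages of $\omega$ on $Y_k$ is $x+O(1/\tau)$, the error being
bounded by the total variation of $\omega$. This proves the first
claim.

The rest follows on summing over $m$. We use \eqref{eq:rho}, and the
fact that only $O(J\delta x)=O(x\ell^{-3})$ of the integers
$0\le m\le x$ fail to be interior.
\end{proof}

Let $e(I)$ be the expected number of points whose level lies in $I$
and whose direction is within $3\delta$ of $J^{-1}\Z$. This includes
every point with level in $I$ which is not a hit.

\begin{lemma}\label{lem:boundary}
We have
$\sum_ap(a)\,e\big([a-\kappa,a+L(a))\big)\ll_\kappa\mu\,\ell^{-2}$.
\end{lemma}

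\begin{proof}
Let $T^{9/10}\le Y\le T$. We have
\begin{equation*}
\frac{m}{k+1/2}=\frac{s_{mk}}{\tilde G(s_{mk})}
=\frac{s_{mk}}{G(s_{mk})}+O(\tau\ell).
\end{equation*}
So the points of level at most $2Y$, with direction within $3\delta$
of $J^{-1}\Z$, have $k\ll\sqrt Y$ and have $m/(k+1/2)$ in one of $J+1$
fixed intervals of length $O(\delta)$. Their number is
$O(J(\delta Y+\sqrt Y))=O(Y\ell^{-3})$. Each level belongs to
$O(\ell/\kappa)$ of our intervals, whence
\begin{equation*}
\sum_{a\le Y}e\big([a-\kappa,a+L(a))\big)\ll_\kappa Y\ell^{-2}.
\end{equation*}
In case (A) take $Y=T$. In case (B) sum over dyadic $Y$.
\end{proof}

\subsection{Empty windows}

Equation \eqref{eq:BS} is homogeneous, so that windows at $E$ and
$9E$, for example, are correlated. The next definition isolates this
effect.

\paragraph{Definition:} For base points $E=x^2\ge E'=x'^2$ put
\begin{equation}\label{eq:eta}
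\alpha=\frac{x'}{x},\qquad\eta=\frac1{\tau^2x'}.
\end{equation}
An integer $0\le m\le x$ is \emph{aligned} if $\|m\alpha\|\le\eta$.
The two base points are \emph{resonant} if $x-x'>T^{-1/10}$ and at
least $x/\ell^3$ integers are aligned.

\begin{proposition}\label{prop:empty}
Let $r$ be fixed, let $I_1,\dots,I_r$ be disjoint windows with base
points $E_1,\dots,E_r$, and let $\Pi$ be the probability that all of
them are empty.

(i) If no two base points are resonant, then
$\Pi\ll e^{-\rho\sum|I_i|}$, and
\begin{equation*}
\Pi=e^{-\rho\sum|I_i|}
\Big(1+O\Big(\ell^{-2}+\sum_ie(I_i)\Big)\Big).
\end{equation*}

(ii) If $E_1>E_2$ is the only resonant pair, then
$\Pi\ll e^{\rho|I_1|/2}e^{-\rho\sum|I_i|}$.
\end{proposition}

\begin{proof}
Consider the points with direction in $A_j$ and level in one of the
windows. Let $\nu_j$ be the number of hits among them, and $\nu_j'$
the number of the others. By independence,
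\begin{equation*}
\Pi=\prod_{j=1}^J\big(1-\PP(\nu_j+\nu_j'\ge1)\big).
\end{equation*}
Lemma \ref{lem:mean} gives $\EE\nu_j\ll\ell/J$ and
$\sum_j\EE\nu_j=\rho\sum|I_i|+O(\ell^{-2})$. Since
$\PP(\nu_j\ge1)\ge\EE\nu_j-\EE\binom{\nu_j}{2}$,
\begin{equation*}
\Pi\le\exp\Big(-\rho\sum_i|I_i|+\sum_j\EE\binom{\nu_j}{2}
+O(\ell^{-2})\Big).
\end{equation*}
By proposition \ref{prop:pairs}, the sum over $j$ here is
$O(\ell^{-2})$ in case (i), and at most $\rho|I_1|/2+O(\ell^{-2})$ in
case (ii). This proves all the upper bounds.

For the lower bound, $\EE\nu_j\le1/2$ implies
\begin{equation*}
\Pi\ge\prod_j(1-\EE\nu_j-\EE\nu_j')_+
\ge\Big(1-2\sum_j\EE\nu_j'\Big)\prod_j(1-\EE\nu_j).
\end{equation*}
It remains to note that $\sum_j\EE\nu_j'\le\sum_ie(I_i)$ and
$\sum_j(\EE\nu_j)^2\ll\ell^2/J$.
\end{proof}

\subsection{The factorial moments}

\begin{proposition}\label{prop:moments}
For every fixed $r\ge1$,
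\begin{equation*}
\EE\,W(W-1)\cdots(W-r+1)=\mu^r\big(1+O_{r,\kappa}(\ell^{-2})\big).
\end{equation*}
\end{proposition}

\begin{proof}
The left side is the sum of $\EE X_{a_1}\cdots X_{a_r}$ over the
tuples of distinct $a_i$. Call $a$ and $a'$ \emph{linked} if they are
resonant or $|a-a'|\le\ell^2$. By lemma \ref{lem:resonant}, each $a$
is linked to at most $T^{o(1)}$ others. Note also that
$p(a)\le\ell^2T^{-9/10}$ and $\ell^{-2}\ll\mu\ll\ell^3$.

Suppose that no two of the $a_i$ are linked. The variable $X_a$ is the
indicator that $[a,a+L(a))$ is empty, minus the indicator that
$[a-\kappa,a+L(a))$ is empty. We expand the product, and apply
proposition \ref{prop:empty}(i), with base points $a_i$, to each of
the $2^r$ terms. This gives
\begin{equation*}
\EE\prod_iX_{a_i}=\prod_i(1-e^{-\rho\kappa})p(a_i)\cdot
\Big(1+O\Big(\ell^{-2}+\sum_ie\big([a_i-\kappa,a_i+L(a_i))\big)
\Big)\Big).
\end{equation*}
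The sum of $\prod p(a_i)$ over the tuples with a linked or repeated
entry is at most $T^{-9/10+o(1)}$. Therefore, by lemma
\ref{lem:boundary}, the tuples without links contribute
$\mu^r(1+O(\ell^{-2}))$.

Now suppose that the tuple contains a linked pair $a'<a$. Choose one
representative from each connected component of the graph of links,
with $a'$ among them. If $X_{a_1}\cdots X_{a_r}=1$, then the intervals
$[a_i,a_i+L(a_i))$ are empty. They are also disjoint, since each is
immediately preceded by a non-empty cell of the grid. Apply
proposition \ref{prop:empty} to the intervals at the representatives
and at $a$. Only the pair $(a,a')$ can be resonant, so that
\begin{equation*}
\EE\prod_iX_{a_i}\ll p(a)^{1/2}\prod_{\text{representatives}}p(a_i).
\end{equation*}
Given the representatives, there are at most $T^{o(1)}$ choices for
the rest of the tuple. Hence all these tuples contribute at most
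$T^{-9/20+o(1)}$, which is $O(\mu^r\ell^{-2})$.
\end{proof}

\section{Counting pairs of hits in one sector}
\label{sec:pairs}

Within a sector, $t_j$ translates the graph of $\tilde G$ and $t_j'$
tilts it. Two points with different directions can therefore be moved
independently of each other. Points with almost equal directions
cannot, and we have to count them separately.

\subsection{Statement of the bound}

\begin{proposition}\label{prop:pairs}
Let $I,I'$ be windows, possibly equal, with base points $E\ge E'$.
Let $N$ be the number of pairs of distinct points in a common sector,
of which the first is a hit for $I$ and the second is a hit for $I'$.
If the base points are not resonant, then $\EE N\ll\ell^{-2}$. If they
are resonant, then
\begin{equation*}
\EE N\le\tfrac12\rho|I|+O(\ell^{-2}).
\end{equation*}
\end{proposition}

We keep the notation \eqref{eq:eta}, and note that $\eta\le T^{-2/5}$.

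\subsection{The resonances}

\begin{lemma}\label{lem:resonant}
If $E$ and $E'$ are resonant, then there are integers
$1\le c<d\le2\ell^3$ with
\begin{equation}\label{eq:rational}
|x'-cx/d|\ll\ell^3\eta.
\end{equation}
In particular $|E'-(c/d)^2E|\le T^{o(1)}$, and no two consecutive
integers are aligned.
\end{lemma}

\begin{proof}
Some two aligned integers differ by $d$, where $1\le d\le2\ell^3$.
Let $c$ be the integer nearest to $d\alpha$, so that $0\le c\le d$ and
$\beta:=|d\alpha-c|\le2\eta$.

Suppose that $\beta>0$. As $m\in[0,x]$ runs through a residue class
modulo $d$, the numbers $m\alpha$ form, modulo $1$, a progression of
step $\pm\beta$ and total length at most $\beta x/d$. It meets at most
$\beta x/d+3$ of the intervals $[n-\eta,n+\eta]$, $n\in\Z$, and each
of them in at most $2\eta/\beta+1\le4\eta/\beta$ terms. Summing over
the classes,
\begin{equation*}
x/\ell^3\le4\eta x+12d\eta/\beta.
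\end{equation*}
Hence $\beta x/d\ll\ell^3\eta$, which is \eqref{eq:rational}. This is
trivially true also when $\beta=0$.

We have $c\ne0$ because $x'$ is large, and $c\ne d$ because
$x-x'>T^{-1/10}$. Thus $\|\alpha\|\ge1/(2d)>2\eta$, which excludes
consecutive aligned integers. Finally
$|E'-(c/d)^2E|\ll\ell^3\eta x'=\ell^3\tau^{-2}$.
\end{proof}

\subsection{Proof of proposition \ref{prop:pairs}}

Write the two points as $(m,k)$ and $(m',k')$. Here $m,m'$ are
interior for their windows, and $m/x$, $m'/x'$ lie in the same sector
$A_j$. Recall that $k,k'$ are determined by $m,m'$.

\paragraph{Step 1: the pairs with $|m\alpha-m'|>\eta$.}
Put $w=1-(m/x)^2$ and $w'=1-(m'/x')^2$. Since $m/x\ge2\delta$,
\begin{equation*}
D:=x'|w-w'|\ge\delta\,|m\alpha-m'|.
\end{equation*}
By \eqref{eq:monotone}, a hit with the given $m$ requires
$\|x\tilde G(m/x)-1/2\|\ll\ell/x$, and similarly for $m'$. In terms of
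$u=t_j+t_j'w$ and $t_j'$, these two conditions read
\begin{equation*}
\|xu+c_1\|\ll\ell/x,\qquad\|x'u\pm Dt_j'+c_2\|\ll\ell/x',
\end{equation*}
where $c_1,c_2$ are not random. The pair $(u,t_j')$ has density
$O(\tau^{-2})$, and both of its coordinates are $O(\tau\ell)$. The
first condition restricts $u$ to a set of measure $O(\tau\ell^2/x)$.
For each $u$, the second restricts $t_j'$ to a set of measure
$O\big((\tau\ell+D^{-1})\ell/x'\big)$. So the probability of both hits
is
\begin{equation*}
\ll\frac{\ell^4}{xx'}\Big(1+\frac1{\tau\delta|m\alpha-m'|}\Big).
\end{equation*}
For a given $m$ there are $O(x'/J)$ values of $m'$, and the sum of
$|m\alpha-m'|^{-1}$ over them is $O(\eta^{-1}+\ell)=O(\tau^2x')$. As
$\tau/\delta\ll1/J$, the sum of the probabilities over $m'$ is
$O(\ell^4/(xJ))$. The sum over all $m\le x$ is then
$O(\ell^4/J)=O(\ell^{-2})$.

\paragraph{Step 2: the pairs with $|m\alpha-m'|\le\eta$.}
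Suppose first that $x-x'\le T^{-1/10}$. Then $|m\alpha-m|\le x-x'$, so
that $m'=m$. By \eqref{eq:monotone}, $|k-k'|\ll x-x'+\ell/x'=o(1)$.
The two points coincide, and there are no such pairs.

In the remaining case, $m$ is aligned and determines $m'$. By lemma
\ref{lem:mean}, the expected number of the pairs is at most
\begin{equation*}
\big(1+O(\tau\ell)\big)\frac{|I|}{2x}\sum_{m\text{ aligned}}P(m/x).
\end{equation*}
If the base points are not resonant, the sum has fewer than $x/\ell^3$
terms, and this expression is $O(\ell^{-2})$. If they are resonant,
then by lemma \ref{lem:resonant} the sum contains no two consecutive
integers. Since $P$ is Lipschitz, it is at most
$\frac12\sum_{0\le m\le x}P(m/x)+O(1)=\rho x+O(1)$. This gives
$\rho|I|/2+O(\ell^{-2})$. \qed

\section{Recoupling}
\label{sec:recouple}

From now on $q$ is the random function \eqref{eq:random}.

\subsection{An asymptotic formula for the eigenvalues}
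\label{subsec:CdV}

We use the following result of Colin de Verdi\`ere
\cite[section 6]{CdV}; see also~\cite{Bl}. His quantization condition
for a metric $dr^2+R(r)^2d\varphi^2$ is
$\pi^{-1}\int(\lambda-m^2/R^2)_+^{1/2}\,dr=k+1/2-m$, and in the
coordinates \eqref{eq:metric} this is \eqref{eq:BS}.

\begin{theorem}[Colin de Verdi\`ere]\label{thm:CdV}
Let $q\in C^\infty[-1,1]$ and $h>0$. The eigenvalues of $g_q$ with
angular momentum $\pm m$ can be listed as $\Lambda_{mk}$, $k\ge m$, in
such a way that
\begin{equation*}
\Lambda_{mk}=\lambda_{mk}+v_q\Big(\frac m{k+1/2}\Big)
+O_q\Big(\frac1{k+1}\Big)
\end{equation*}
uniformly in $0\le m\le k$, where $v_q$ is continuous on $[0,1]$.
\end{theorem}

For a bounded array $V$, let $\Delta^V(T)$ be the length of the
longest open subinterval of $[0,T]$ containing none of the numbers
$\lambda_{mk}+V_{mk}$. Then $\Delta^V(T)=\Delta^0(T)+O(1)$, and by
theorem \ref{thm:CdV},
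\begin{equation}\label{eq:O1}
\Delta(T)=\Delta^0(T)+O_q(1).
\end{equation}

\subsection{Splitting the random metric}

\begin{lemma}\label{lem:split}
For each large $T$ one can realize on one probability space the
function $q$, a random function $q^\flat$, and variables $t_j,t_j'$
distributed as in section \ref{sec:model} and independent of
$q^\flat$, so that outside an event of probability $O(1/T)$,
\begin{equation*}
\|q-q^\flat\|_{C^2}\le\tau^{1/2},\qquad
\|G_q-\tilde G_{q^\flat}\|_\infty\le T^{-2}.
\end{equation*}
\end{lemma}

\begin{proof}
If $F$ is a polynomial with $F(0)=0$, then the polynomial
\begin{equation*}
Q(z)=2F'(0)+2z^2\int_0^1\frac{F''(z^2v)}{\sqrt{1-v}}\,dv
\end{equation*}
satisfies $\A Q=F$. This is clear for $F=w$. For $F=w^{n+1}$, $n\ge1$,
it is the identity
$2n(n+1)\,\mathrm B(n,\frac12)\,\mathrm B(n+\frac12,\frac32)=\pi$ for
the Beta function.

Apply this to the $2J$ polynomials $b_j(w)-b_j(0)$ and $wb_j(w)$. We
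obtain polynomials $Q_1,\dots,Q_{2J}$ of degree at most $2K$, and by
Markov's inequality $\|Q_i\|_{C^2}\le K^{O(1)}$. Write
\begin{equation*}
Q_i(\cos\theta)=\sum_{n\le2K}\sigma_n\gamma_{i,n}\cos n\theta.
\end{equation*}
By \eqref{eq:sigma}, the vectors $\gamma_i\in\R^{2K+1}$ have length at
most
\begin{equation*}
K^{O(1)}\exp\big((2K)^{1/50}\big)\le\exp(\ell^{4/5}).
\end{equation*}
Hence the matrix
$\mathrm{Id}-\tau^2\sum_i\gamma_i\gamma_i^{\mathsf T}$ is positive
definite. Let $\xi^\flat$ be a centred Gaussian vector with this
covariance, and let $\zeta_1,\dots,\zeta_{2J}$ be centred Gaussians of
variance $\tau^2$, all independent of each other and of
$(\xi_n)_{n>2K}$. Then $\xi^\flat+\sum_i\zeta_i\gamma_i$ is a standard
Gaussian vector, which we take as $(\xi_n)_{n\le2K}$. Thus
\begin{equation*}
q=q^\flat+\sum_i\zeta_iQ_i,
\end{equation*}
where $q^\flat$ is independent of the $\zeta_i$.

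Define $t_j,t_j'$ to be the corresponding $\zeta_i$, except that a
value outside $[-\tau\ell,\tau\ell]$ is replaced by an independent
sample from $\omega$. A replacement occurs with probability
$O(Je^{-\ell^2/2})=O(1/T)$. If none occurs, then
$\|q-q^\flat\|_{C^2}\le\tau\ell JK^{O(1)}$. Moreover, by \eqref{eq:G},
\eqref{eq:Gtilde} and lemma \ref{lem:bump}, which also gives
$b_j(0)\le T^{-2}$, we have
$\|G_q-\tilde G_{q^\flat}\|_\infty\ll J\tau\ell T^{-2}$.
\end{proof}

Suppose that $q\in\Omega_B$ and that the two bounds of the lemma hold.
Then $q^\flat\in\Omega_{2B}$, and by \eqref{eq:monotone},
\begin{equation}\label{eq:transfer}
\rho^\flat:=\rho(q^\flat)=\rho+O(\tau^{1/2}),\qquad
\lambda_{mk}=\tilde\lambda_{mk}\big(1+O(T^{-2})\big).
\end{equation}
Here $\lambda_{mk}$ belongs to $q$, and $\tilde\lambda_{mk}$ to the
model built on $q^\flat$. So we may condition on $q^\flat$, apply
section \ref{sec:model}, and return to $q$ at the cost of moving the
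levels below $2T$ by $O(1/T)$.

\subsection{Proof of theorem \ref{thm:as}}

By \eqref{eq:O1} we may replace $\Delta$ by $\Delta^0$. The sets
$\Omega_B$ exhaust $\{h>0\}$, so it suffices to work on the event
$q\in\Omega_B$. Fix $0<\epsilon<1$, and take $V=0$ and $\kappa=1$.

\paragraph{Step 1: the upper bound.}
Let $\rho^\flat L=\ell+(1+\epsilon)\log\ell$. By proposition
\ref{prop:empty} with $r=1$, the probability that $[a,a+L)$ is empty
for some integer $a\in[T/2,T]$ is $O(\ell^{-1-\epsilon})$. This is
summable over $T=2^n$. By \eqref{eq:transfer} and the Borel--Cantelli
lemma, almost surely for all large integers $a$ there is a
$\lambda_{mk}$ between $a-1$ and
$a+(\log a+(1+\epsilon)\log\log a)/\rho+O(1)$. Hence almost surely
\begin{equation}\label{eq:upper}
\rho\Delta^0(T)\le\log T+(1+\epsilon)\log\log T+O_q(1).
\end{equation}

\paragraph{Step 2: the lower bound for all $T$.}
Use rule (A) with $y=-\epsilon\log\ell$, so that
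$\mu\asymp\ell^\epsilon$. Theorem \ref{thm:model} with
$r\ge2/\epsilon$ gives $\PP(W=0)\ll\ell^{-2}$. If $W\ge1$, then
\begin{equation*}
\rho\Delta^0(2T)\ge\log T-\epsilon\log\log T-1.
\end{equation*}
By the Borel--Cantelli lemma, this holds almost surely for all large
$T=2^n$. Since $\Delta^0$ is nondecreasing and $\epsilon$ is
arbitrary, the lower limit in the theorem is at least $0$.

\paragraph{Step 3: the exceptionally long gaps.}
Use rule (B) with $y=(1-\epsilon)\log\ell$. Again
$\mu\asymp\ell^\epsilon$, so that $\PP(W=0)\to0$. If $W\ge1$, then for
some $a\in[T^{9/10},T]$,
\begin{equation*}
\rho\Delta^0(2a)\ge\log a+(1-\epsilon)\log\log a-1.
\end{equation*}
Letting $T\to\infty$, we see that almost surely this inequality holds
for arbitrarily large $a$. Together with \eqref{eq:upper}, it shows
that the upper limit equals $1$.

\medskip

Finally, we use theorem \ref{thm:gumbel}, whose proof relies only on
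steps 1 and 2. It shows that $(\rho\Delta(T)-\log T)/\log\log T$ tends
to $0$ in probability, and hence almost surely along a subsequence. So
the lower limit equals $0$. \qed

\subsection{Proof of theorem \ref{thm:gumbel}}

The correction $v_q$ has the same order as the fluctuations, and it
depends on $q$. We therefore first treat a non-random bounded array
$V$, and prove a stronger statement for it. Put
$Z^V(T)=\rho\Delta^V(T)-\log(\rho T)$. We claim that for every Borel
set $D\subset\{h>0\}$,
\begin{equation}\label{eq:stable}
\PP\big(q\in D,\ Z^V(T)\le y\big)\longrightarrow
\PP(q\in D)\exp(-e^{-y}).
\end{equation}

By approximation in $L^1$, we may replace the indicator of $D$ by a
bounded Lipschitz function $F\ge0$ on $C^2[-1,1]$ which vanishes
outside some $\Omega_B$. We may assume that $|V_{mk}|\le B$. Condition
on $q^\flat$, and use rule (A) with $y+\log\rho^\flat$ in place of
$y$. Thus $\rho^\flat L=\log(\rho^\flat T)+y$, and
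\begin{equation*}
\mu=\frac{1-e^{-\rho^\flat\kappa}}{\rho^\flat\kappa}\,e^{-y}+o(1)
=e^{-y}\big(1+O(\kappa)\big)+o(1).
\end{equation*}
Since $F(q)-F(q^\flat)\to0$ in probability, theorem \ref{thm:model}
gives
\begin{equation}\label{eq:W0}
\EE\big[F(q)1_{W=0}\big]=\exp(-e^{-y})\,\EE F(q)+O(\kappa)+o(1).
\end{equation}
For $q\in\Omega_B$, outside an event of probability $o(1)$, we have
\begin{equation}\label{eq:sandwich}
Z^V(T)\le y-2\rho\kappa\ \Longrightarrow\ W=0\ \Longrightarrow\
Z^V(T)\le y+2\rho\kappa.
\end{equation}
Indeed, if $X_a=1$ and $a\le T-L$, then $Z^V(T)\ge y-o(1)$ by
\eqref{eq:transfer}. The remaining values of $a$ contribute
$O_\kappa(\ell/T)$ to $\EE W$, by proposition \ref{prop:empty}.

Conversely, if $Z^V(T)>y+2\rho\kappa$, then two consecutive levels of
the model differ by more than $L+\kappa$, and the lower one is below
$T-1$. By \eqref{eq:upper}, applied at $2T^{9/10}$, the lower one is
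above $T^{9/10}$, except with probability $o(1)$. If it lies in the
cell $[a-\kappa,a)$, then $X_a=1$. This proves \eqref{eq:sandwich}.
Now \eqref{eq:stable} follows from \eqref{eq:W0} and
\eqref{eq:sandwich}, applied at $y\pm O(\kappa)$, on letting
$T\to\infty$ and then $\kappa\to0$.

To finish, fix $\epsilon>0$ and a dense sequence $v_1,v_2,\dots$ in
$C[0,1]$, and put $V^i_{mk}=v_i(m/(k+1/2))$. By step 2 the largest gap
tends to infinity almost surely, so moving finitely many eigenvalues
does not affect it for large $T$. Hence, by theorem \ref{thm:CdV},
almost every $q$ with $h>0$ satisfies
\begin{equation*}
\limsup_{T\to\infty}\rho\,\big|\Delta(T)-\Delta^{V^i}(T)\big|<\epsilon
\end{equation*}
for some $i$. Let $D_i$ be the set of $q$ for which $i$ is the least
such index. Apply \eqref{eq:stable} to $D_i$ and $V^i$, at
$y\pm\epsilon$, and sum over $i$. We find that all the limit points of
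the probability in theorem \ref{thm:gumbel} lie between
$\exp(-e^{-y+\epsilon})$ and $\exp(-e^{-y-\epsilon})$. Letting
$\epsilon\to0$ completes the proof. \qed

\end{document}
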